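\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\DeclareMathOperator{\dir}{dir}
\let\le\leqslant
\let\ge\geqslant

\begin{document}

\title{Hypercubes as sparse universal graphs for trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for all large $d$, every binary tree with at most $2^d$ vertices is a subgraph of the hypercube $Q_{d+1}$, as conjectured by Bhatt and Ipsen in 1985. For $n$-vertex binary trees, the best earlier bound known to us was a hypercube with $O(n\log n)$ vertices, due to Wagner in 1989. More generally, we prove that $Q_d$ contains every tree of maximum degree at most $4$ with at most $(1-o(1))2^{d-1}$ vertices in each colour class. This gives the asymptotic form of Havel's conjecture from 1984, and it is false for maximum degree $5$.
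\end{abstract}

\maketitle

\section{Introduction}

A graph is \emph{universal} for a family of graphs if it contains each of them as a subgraph. One reason to study sparse universal graphs comes from parallel computing: a machine whose network is universal for a family can run, without slowdown, any program designed for a network of that family.

When the host may be built for the purpose, very sparse ones are known. For $n$-vertex trees $O(n\log n)$ edges suffice~\cite{CG}, and $O(n)$ suffice if the degree is bounded~\cite{FP,BCLR89}. Esperet, Joret and Morin~\cite{EJM} obtained $n^{1+o(1)}$ edges for planar graphs, and this was recently extended to all proper minor-closed classes~\cite{DGJMMW}. Much less is known when the host is prescribed. This paper is about the classical instance of that problem: Which hypercubes are universal for the $n$-vertex binary trees? Here a tree is \emph{binary} if its maximum degree is at most $3$.

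The hypercube $Q_d$ is bipartite, with $2^{d-1}$ vertices on each side, so a tree can only fit if both of its colour classes have at most that size. For example, the complete binary tree with $2^d-1$ vertices is not a subgraph of $Q_d$ when $d\ge3$. Havel~\cite{Havel} conjectured in 1984 that every binary tree with exactly $2^{d-1}$ vertices in each colour class spans $Q_d$. Bhatt and Ipsen~\cite{BI} conjectured in 1985 that every binary tree with at most $2^d$ vertices is a subgraph of $Q_{d+1}$.

These conjectures have been verified for special families, such as various caterpillars (see~\cite{BMUW}). For arbitrary $n$-vertex binary trees, Afrati, Papadimitriou and Papageorgiou~\cite{APP} showed that a hypercube with $O(n^{1.71})$ vertices is universal, and Wagner~\cite{Wagner} improved this to $O(n\log n)$. A hypercube with $O(n)$ vertices is enough if edges may be stretched to paths of bounded length, as shown by Bhatt, Chung, Leighton and Rosenberg~\cite{BCLR92} and by Monien and Sudborough~\cite{MS}. We know of no earlier linear bound without stretching.

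We prove the conjecture of Bhatt and Ipsen in all large dimensions.

\begin{theorem}\label{thm:BI}
For all sufficiently large $d$, the hypercube $Q_{d+1}$ is universal for the trees with at most $2^d$ vertices and maximum degree at most $4$.
\end{theorem}

This follows from our main result, which says that the sizes of the colour classes are asymptotically the only obstruction. For binary trees, this is the asymptotic form of Havel's conjecture. We do not prove the exact form.

\begin{theorem}\label{thm:main}
For every $\eps\in(0,1)$ and all sufficiently large $d$, the hypercube $Q_d$ is universal for the trees of maximum degree at most $4$ with at most $(1-\eps)2^{d-1}$ vertices in each colour class.
\end{theorem}

To deduce Theorem~\ref{thm:BI}, note that each colour class of an $n$-vertex tree meets all $n-1$ edges. If the maximum degree is at most $4$, each class therefore has at least $(n-1)/4$ vertices, and so at most $(3n+1)/4$. Now apply Theorem~\ref{thm:main} in dimension $d+1$ with $\eps=1/5$.

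\medskip
\noindent\textbf{Larger degrees.}
Theorem~\ref{thm:main} fails for maximum degree $5$ whenever $\eps<1/2$. Indeed, grow the complete $4$-ary tree in breadth-first order until one colour class has $\lfloor(1-\eps)2^{d-1}\rfloor$ vertices. The resulting tree has height at most $d/2+1$, and a ball of this radius contains only $(\frac12+o(1))2^{d-1}$ vertices from each side of $Q_d$.

\medskip
\noindent\textbf{Ideas of the proof.}
We let the tree perform a branching random walk that refreshes the coordinates cyclically. Random walks were used by Bhatt and Cai~\cite{BC} and by Leighton, Newman, Ranade and Schwabe~\cite{LNRS} to map trees to hypercubes with small load, though not injectively. A typical vertex of $Q_d$ is at distance about $d/2$ from a given one. A suitable walk can thus spread by a factor of almost $4$ per step, while the tree grows by a factor of at most $3$.

The difficulty lies in avoiding collisions. Steering the walk away from occupied vertices distorts its distribution, and over $\Theta(d)$ steps these distortions add up. We therefore leave the walk untouched. Instead, we translate bounded parts of the tree in a direction chosen to avoid collisions, and \emph{cancel} the translation further down on most branches. A typical vertex is then affected by only a bounded number of distorted choices.

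This embeds a sparse skeleton of the tree. The rest is added with a hypergraph matching theorem. Removing small subtrees and long paths is a standard step in embedding trees (see for example~\cite{AKS,Montgomery}), and hypergraph matchings were used to find Hamilton cycles in subgraphs of hypercubes in~\cite{CEGKO}.

\medskip
\noindent\textbf{Paper organization.}
Section~\ref{sec:prel} collects the tools. In Section~\ref{sec:universal} we state a technical theorem about sparse trees and derive Theorem~\ref{thm:main} from it. The technical theorem is proved in Section~\ref{sec:skeleton}.

\section{Preliminaries}\label{sec:prel}

Asymptotic notation refers to $d\to\infty$, with all other parameters fixed.

\subsection{Hypercubes and signatures}

The vertex set of $Q_d$ is $\mathbb{F}_2^d$, with standard basis $e_1,\dots,e_d$. An edge from $x$ to $x+e_i$ has \emph{direction} $i$. When we speak of a sum of directions, we mean the sum of the corresponding basis vectors.

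Let $b\ge1000$ be a multiple of $4$, and let $B=\lfloor d/b\rfloor$. Partition the directions into \emph{blocks} $I_0,\dots,I_{b-1}$, each of size $B$ or $B+1$. The \emph{signature} $\sigma(x)\in Q_b$ of $x\in Q_d$ records the parity of the number of ones of $x$ in each block. The map $\sigma$ is a linear graph homomorphism, and each of its fibres has $2^{d-b}$ elements.

Write $f_0,\dots,f_{b-1}$ for the basis of $Q_b$, with indices taken modulo $b$. The vectors $c_j=f_0+\dots+f_{j-1}$, for $j\ge0$, form a cycle $\Gamma$ of length $2b$. Let
\[
W=\Gamma+\operatorname{span}(f_0,f_{b/2}).
\]
The skeleton will have all its signatures in $W$, and the rest of the tree will have none there. Call a subset of $Q_b$ \emph{thin} if it is a union of at most $16$ translates of $\Gamma$.

\begin{lemma}\label{lem:thin}
For every $\eps>0$, we can choose $b$ and an integer $t_1$ so that the following holds for every thin set $W'$. Every vertex of $Q_b$ has a neighbour outside $W'$, and a simple random walk in $Q_b-W'$ with at least $t_1-2$ steps, wherever it starts, ends at any given vertex with probability at most $(1+\eps/4)2^{1-b}$.
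\end{lemma}

\begin{proof}
Distances along $\Gamma$ agree with distances in $Q_b$, so no three vertices of $\Gamma$ are pairwise at distance $2$. Hence every vertex of $Q_b$ has at most $2$ neighbours in $\Gamma$, and at most $32$ in $W'$. Also, at most $32b^2$ edges meet $W'$.

Each component of $Q_b-W'$ has minimum degree at least $b-32$, and thus at least $2^{b-32}$ vertices. If there were two components, the edge-isoperimetric inequality would give at least $2^{b-32}>32b^2$ edges leaving the smaller one. So $Q_b-W'$ is connected. It is bipartite, so along times of the appropriate parity, the probability of being at a vertex $p$ tends to
\[
\frac{\deg p}{|E(Q_b-W')|}\le\frac{b}{b2^{b-1}-32b^2}.
\]
For large $b$ this is at most $(1+\eps/8)2^{1-b}$. There are finitely many thin sets, so one value of $t_1$ works for all of them.
\end{proof}

\subsection{Probabilistic tools}

The first lemma is a standard exponential martingale bound.

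\begin{lemma}\label{lem:mart}
Let $Z_1,\dots,Z_m\in[0,c]$ be adapted to a filtration $(\mathcal F_j)$, and let $\mu_j=\E[Z_j\mid\mathcal F_{j-1}]$. For all $a,u>0$, with probability at least $1-e^{-u}$ we have
\[
\sum_j Z_j\le e^a\sum_j\mu_j+\frac{cu}{a}.
\]
\end{lemma}

\begin{proof}
By convexity, $e^{aZ_j/c}\le1+(e^a-1)Z_j/c$. Hence $\exp\big(\sum_j(aZ_j-(e^a-1)\mu_j)/c\big)$ has expectation at most $1$. Apply Markov's inequality and the bound $(e^a-1)/a\le e^a$.
\end{proof}

\begin{lemma}\label{lem:sum}
Let $s$ be fixed. Consider $s$ random directions, each of which takes any given value with probability $O(1/d)$ conditionally on the previous ones. Their sum equals any given vector with probability $O(d^{-s/2})$.
\end{lemma}

\begin{proof}
If the sum is $y$, then $y$ has at most $s$ ones, and every other direction that occurs does so at least twice. So $O(d^{s/2})$ sequences have sum $y$, and each has probability $O(d^{-s})$.
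\end{proof}

\subsection{Hypergraph matchings}

We use the following theorem of Delcourt and Postle, which builds on work of Pippenger and Spencer~\cite{PS} and Kahn~\cite{Kahn}. It is a weak form of their theorem on bipartite hypergraphs, in the case where no submatchings are forbidden.

\begin{theorem}[\cite{DP}]\label{thm:DP}
Let $k\ge2$ and $\beta,\eta>0$, and let $D$ be sufficiently large in terms of these. Let $\mathcal H$ be a hypergraph and $\mathcal U\subseteq V(\mathcal H)$. Suppose that every edge has at most $k$ vertices, exactly one of which is in $\mathcal U$. Suppose also that the vertices of $\mathcal U$ have degree at least $(1+\eta)D$, that all other vertices have degree at most $D$, and that any two vertices lie in at most $D^{1-\beta}$ common edges. Then $\mathcal H$ has a matching covering $\mathcal U$.
\end{theorem}

\subsection{Skeletons}

\begin{lemma}\label{lem:skeleton}
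Let $K\ge22$, and let $T$ be a tree of maximum degree at most $4$ with at least $K$ vertices. There is a rooted tree $S$ with $V(S)\subseteq V(T)$ such that:
\begin{enumerate}
\item $|S|\le100|T|/K$, and every vertex of $S$ has at most $3$ children;
\item $T$ is obtained from $S$ by first replacing some edges, called \emph{links}, by paths of length $2\ell+1$ with $22\le\ell\le K$, and then attaching trees with fewer than $K$ vertices, each by a single edge.
\end{enumerate}
\end{lemma}

\begin{proof}
Root $T$ at a leaf. Let $T'$ be the subtree formed by the vertices with at least $K$ descendants, counting themselves. The components of $T-V(T')$ have fewer than $K$ vertices. At most $|T|/K$ vertices of $T'$ have no child in $T'$. So the root and the vertices whose number of children in $T'$ is not $1$ divide $T'$ into at most $2|T|/K$ paths.

Cut each path into segments of length $2K+1$ and a shorter remainder, and replace each segment by a link. If the remainder has at least $45$ edges, replace a longest subpath of odd length in it by a link as well. Each remainder now has at most $44$ edges. The resulting tree $S$ has at most $1+|T|/(2K+1)+88|T|/K\le100|T|/K$ vertices.
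\end{proof}

We call $S$ the \emph{skeleton}, and the components of $T-V(S)$ the \emph{pieces}. Since the path of a link has odd length, each vertex $y$ of a piece has a unique nearest vertex in $S$, its \emph{anchor}. Let $t(y)$ be the distance in $T$ from $y$ to its anchor. With $M=11K^2$, every piece has at most $M$ vertices, and every vertex of $S$ is the anchor of at most $M$ vertices.

\section{Universality of the hypercube}\label{sec:universal}

Given a homomorphism $\varphi$ from a rooted tree to $Q_d$, let $\dir(v)$ be the direction of the image of the edge from $v$ to its parent. For the root, set $\dir(v)=1$. The following technical theorem says that a sparse tree has an embedding that is as evenly spread as a random set of vertices with the same signatures.

\begin{theorem}\label{thm:tech}
Let $b\ge1000$ be a multiple of $4$ and let $\delta>0$. There is $\rho>0$ such that the following holds for every $M\ge1$ and all sufficiently large $d$. Let $S$ be a rooted tree with at most $\rho2^d$ vertices, each with at most $3$ children. Let $w\colon V(S)\to[0,M]$ satisfy $\sum_vw(v)\le2^d$.

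Then there are a homomorphism $\pi\colon S\to Q_b$ with image in $W$, and a random homomorphism $\varphi\colon S\to Q_d$ with $\sigma\circ\varphi=\pi$, such that:
\begin{enumerate}
\item With probability at least $1/2$, the map $\varphi$ is injective and every vertex of $Q_d$ has at most $\delta d$ neighbours in $\varphi(S)$.
\item For any functions $g_v\colon Q_d\to[0,d^{-10}]$ with $\sum_xg_v(x)\le w(v)$ for all $v\in V(S)$, with probability at least $1-e^{-5d}$ we have
\begin{align}
\sum_vg_v(\varphi(v))&\le\delta+2^{b-d}\sum_v\ \sum_{x:\,\sigma(x)=\pi(v)}g_v(x),\label{eq:load}\\
\sum_{v:\,\dir(v)=i}g_v(\varphi(v))&\le d^{-2/3}\qquad\text{for every direction $i$.}\label{eq:dir}
\end{align}
\end{enumerate}
\end{theorem}

We first explain how this implies the main result.

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Theorem~\ref{thm:tech}]
Take $b$ and $t_1$ from Lemma~\ref{lem:thin}. Put $\delta=\eps/(8(8b)^{22})$, and take $\rho$ from Theorem~\ref{thm:tech}. Choose an integer $K\ge22$ with
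\[
100/K\le\rho\qquad\text{and}\qquad4^{t_1}\cdot100/K\le\eps2^{-b}/8,
\]
and let $M=11K^2$.

Let $T$ be a tree as in Theorem~\ref{thm:main}. If $|T|<K$, we can give each edge its own direction, so assume $|T|\ge K$. Let $S$ be the skeleton of $T$, and let $w(v)$ be the number of vertices anchored at $v$. Let $\pi$ and $\varphi$ be given by Theorem~\ref{thm:tech}.

\medskip
\noindent\emph{Variables.}
We associate with each vertex $y$ of a piece a set $X(y)$ of $t(y)$ formal variables. Different pieces use different variables. Suppose that the path of a link $uv$, where $u$ is the parent of $v$, is
\[
u,x_1,\dots,x_\ell,x'_\ell,\dots,x'_1,v.
\]
We introduce variables $a_1,\dots,a_\ell$ and set
\[
X(x_k)=\{a_1,\dots,a_k\},\qquad X(x'_k)=\{a_2,\dots,a_{k+1}\}\ \ (k<\ell),\qquad X(x'_\ell)=X(x_\ell).
\]
Any other vertex $y$ of a piece has a variable of its own. Its set $X(y)$ consists of this variable and the variables of its neighbour towards the anchor, where vertices of $S$ have none. Two vertices of the same piece have different sets, except for the \emph{middle pair} $x_\ell,x'_\ell$.

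Suppose that each variable is given a direction. Then a homomorphism $S\to Q_d$ extends to a homomorphism $T\to Q_d$: send $y$ to the image of its anchor plus the sum of the directions of $X(y)$. In the same way, giving each variable a block extends $\pi$ to a homomorphism $T\to Q_b$.

\medskip
\noindent\emph{Choosing the blocks.}
We choose the blocks at random, independently in different pieces, moving away from the skeleton.

In a piece that does not come from a link, put $W'=W$. In the piece of a link $uv$, first fix the block $I_\alpha$ of $a_1$ so that $\pi(x_1)\notin W$, and put
\[
W'=W+\operatorname{span}(\pi(u)+\pi(v),f_\alpha).
\]
In both cases $W'$ is thin. Each remaining variable first appears at some vertex $y$, where $y=x_k$ for the variable $a_k$. We choose its block so that $\pi(y)$ is a uniformly random neighbour, outside $W'$, of the signature of the preceding vertex.

In the piece of a link, each $\pi(x'_k)$ is obtained from $\pi(x_{k+1})$, or from $\pi(x_\ell)$ if $k=\ell$, by a fixed translation that preserves $W'$. It follows that no vertex $y$ of a piece has $\pi(y)\in W$. Moreover, if $t(y)\ge2$ then $\pi(y)$ is distributed as the end of a simple random walk in $Q_b-W'$ with at least $t(y)-2$ steps, from some random starting vertex.

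Only one colour class of $T$ can be mapped to a given $p\in Q_b$. At most $4^{t_1}|S|\le\eps2^{d-b}/8$ vertices have $t(y)<t_1$. By Lemma~\ref{lem:thin}, the expected number of vertices of pieces with $\pi(y)=p$ is therefore at most
\[
(1+\eps/4)2^{1-b}(1-\eps)2^{d-1}+\eps2^{d-b}/8\le(1-5\eps/8)2^{d-b}.
\]
The pieces are independent and have bounded size. By Chebyshev's inequality, we can fix the blocks so that
\begin{equation}\label{eq:classes}
|\{y\in V(T)\setminus V(S):\pi(y)=p\}|\le(1-\eps/2)2^{d-b}\qquad\text{for all $p\in Q_b$.}
\end{equation}

\medskip
\noindent\emph{Choosing the skeleton.}
Now give each variable an independent uniformly random direction in its block. Each value has probability at most $2b/d$. Let $\xi_y$ be the sum of the directions of $X(y)$. For $z\in Q_d$, define
\[
g^z_v(x)=\sum_y\Prob(x+\xi_y=z),
\]
where the sum is over the vertices $y$ anchored at $v$ with $t(y)\ge22$. Then $\sum_xg^z_v(x)\le w(v)$. Lemma~\ref{lem:sum}, applied to $22$ of the variables, gives $g^z_v=O(d^{-11})$. By a union bound over $z$, we can fix an outcome of $\varphi$ that satisfies conclusion~(1) of Theorem~\ref{thm:tech}, as well as \eqref{eq:load} and~\eqref{eq:dir} for all the families $g^z$.

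Extend $\varphi$ to $T$ using the random directions. The vertices of pieces avoid $\varphi(S)$, because their signatures lie outside $W$. We claim that, for every $z\in Q_d$,
\begin{equation}\label{eq:total}
\sum_{y\notin V(S)}\Prob(\varphi(y)=z)\le1-\eps/4.
\end{equation}
The double sum in~\eqref{eq:load} for $g^z$ counts the vertices $y$ with $t(y)\ge22$ and $\pi(y)=\sigma(z)$. By~\eqref{eq:classes}, the vertices with $t(y)\ge22$ thus contribute at most $1-\eps/2+\delta$.

For $1\le t\le21$, at most $\delta d^t$ walks of length $t$ lead from $\varphi(S)$ to $z$, and each vertex of $S$ is the anchor of at most $4^t$ vertices with $t(y)=t$. These vertices contribute at most $\delta d^t\cdot4^t(2b/d)^t=(8b)^t\delta$. The sum over $t$ is at most $\eps/8$, which proves~\eqref{eq:total}.

\medskip
\noindent\emph{Placing the pieces.}
If $X(y')\not\subseteq X(y)$, then conditioning on all but one variable gives
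\begin{equation}\label{eq:pair}
\Prob(\varphi(y)=z,\ \varphi(y')=z')\le\frac{2b}{d}\,\Prob(\varphi(y)=z)\qquad\text{for all }z,z'.
\end{equation}
The two vertices of a middle pair have adjacent images. So $\varphi$ is injective on any given piece with probability $1-O(1/d)$. Also, the image of a given piece contains a given vertex with probability $O(1/d)$.

Next fix $z\ne z'$, and consider the expected number of pieces whose image contains both. By~\eqref{eq:total} and~\eqref{eq:pair}, the pairs $y,y'$ other than middle pairs contribute $O(1/d)$. The middle pair of a link $uv$ contributes only if $z+z'=e_i$ with $i=\dir(v)$. As $x'_\ell$ is anchored at $v$ and $t(x'_\ell)\ge22$, this contribution is at most $g^z_v(\varphi(v))+g^{z'}_v(\varphi(v))$. By~\eqref{eq:dir}, the expected number is $O(d^{-2/3})$.

We now define a hypergraph $\mathcal H$, in which $\mathcal U$ is the set of pieces. Let $D'=d^{M+1}$. Consider a piece $J$ and an assignment of directions to its variables that makes $\varphi$ injective on $J$. This assignment has some probability $q\ge d^{-M}$. Add $\lfloor qD'\rfloor$ edges to $\mathcal H$, each consisting of $J$, the vertices of $\varphi(J)$, and a new vertex that lies in no other edge.

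The vertices of $\mathcal U$ have degree $(1-o(1))D'$. By~\eqref{eq:total}, all other vertices have degree at most $D=(1-\eps/4)D'$. Any two vertices lie in $O(d^{-2/3}D')\le D^{1-1/(3M+3)}$ common edges. By Theorem~\ref{thm:DP}, some matching of $\mathcal H$ covers $\mathcal U$. It places the pieces injectively and disjointly, and so extends $\varphi$ to an embedding of $T$ in $Q_d$.
\end{proof}

\section{Embedding the skeleton}\label{sec:skeleton}

In this section we prove Theorem~\ref{thm:tech}. Let $r=1000$ and $\gamma=4^{-201}$. Let $L$ be the largest odd integer not exceeding $(\frac12+\gamma)B$, and put
\[
A=\lfloor(\tfrac12-2\gamma)B\rfloor,\qquad h=\left\lceil\frac{(b+1)L}{r-7}\right\rceil+1.
\]
Note that $hr\le0.51d$ for large $d$.

\subsection{Definition of the embedding}

The root is mapped to $0$, so it suffices to give every edge of $S$ a direction. The depth of an edge is the depth of its lower end.

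\medskip
\noindent\textbf{Patches.}
An \emph{entry edge} is an edge whose depth is a multiple of $r$. The components left after deleting the entry edges are called \emph{patches}. Each has fewer than $3^r$ vertices. Let $P_0(v)$ be the patch containing $v$, and let $P_1(v),P_2(v),\dots$ be the patches met on the way from there to the root. The last of them is the \emph{top} patch. Every other patch will receive a direction, its \emph{offset}, which is used on the entry edge just above it.

At each vertex of depth $1,3,\dots,11$ modulo $r$ that has a child, one edge to a child is \emph{marked}. The choice is made in Lemma~\ref{lem:marks}. We go through the marked edges from the root down. Let $e$ be a marked edge in a patch $P$. Let $P'$ be the lowest patch strictly above $P$ that has an offset not cancelled by an edge above $e$. If $P'$ exists and its root is at most $d/20$ levels above $e$, then $e$ \emph{cancels} the offset of $P'$, meaning that $e$ will receive that direction. No two cancelling edges share a vertex.

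Edges that are neither entry edges nor cancelling edges are \emph{walk edges}. The path from the root of a patch to the root of a patch just below it has at least $r-7$ walk edges.

\medskip
\noindent\textbf{Blocks.}
If a walk edge is the $(jL+i)$-th walk edge on its path from the root, where $1\le i\le L$, we say that it has \emph{phase} $j$ and \emph{rank} $i$. Its direction will lie in $I_{j\bmod b}$.

Suppose that $j$ phases have been completed above the root of a patch $P'$. The offset of $P'$ will lie in $I_0$ if $b/4\le j\bmod b<3b/4$, and in $I_{b/2}$ otherwise. If this offset is cancelled in a patch $P$, the walk edges of $P$ have phases between $j$ and $j+1+(d/20+r)/L\le j+b/8$. Hence:
\begin{equation}\label{eq:star}
\text{in any patch, cancelling edges and walk edges use different blocks.}
\end{equation}

The blocks determine the signature $\pi(v)$ of the image of each vertex $v$. Since $L$ is odd, the walk edges above $v$ contribute some $c_j$. The other edges contribute an element of $\operatorname{span}(f_0,f_{b/2})$. So $\pi(v)\in W$.

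\medskip
\noindent\textbf{Marks.}
The offset of $P_k(v)$ is \emph{live at $v$} if it is not cancelled by an edge on the path from the root to the parent of $v$. If it is not live, it affects neither $\varphi(v)$ nor $\dir(v)$. Let $\lambda_k(v)$ be the number of patches among $P_0(v),\dots,P_{k-1}(v)$ whose offset is live at $v$.

\begin{lemma}\label{lem:marks}
There is an absolute constant $C_0$ such that, for every $\theta\in(0,1/100]$, the marks can be chosen so that $\omega(v)=(1+\theta)^{\lambda_h(v)}$ satisfies
\[
\sum_v(\omega(v)-1)\le C_0\theta|S|\qquad\text{and}\qquad\sum_v(\omega(v)-1)w(v)\le C_0\theta2^d.
\]
\end{lemma}

\begin{proof}
Choose the marks uniformly and independently. Fix $v$ and $1\le k<h$ such that $P_k(v)$ has an offset. Let
\[
m=\min\{k-1,\lfloor d/(20r)\rfloor-1\}\ge(k-1)/11.
\]
In the $m$ patches following $P_k(v)$, the path to $v$ has $6m$ edges at depths where marks occur. Each of them is marked with probability at least $1/3$, independently of the others. All of them are within $d/20$ levels of the root of $P_k(v)$.

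If the offset of $P_k(v)$ is live at $v$, then the marked edges among these cancel distinct offsets of those $m$ patches, so there are at most $m$ of them. By Chernoff's bound, this has probability at most $e^{-m/4}\le e^{-(k-1)/44}$.

If $\lambda_h(v)>t$, then the offset of some $P_k(v)$ with $t\le k<h$ is live. So $\Prob(\lambda_h(v)>t)=O(e^{-t/44})$, and
\[
\E[\omega(v)-1]=\sum_{t\ge0}\theta(1+\theta)^t\,\Prob(\lambda_h(v)>t)=O(\theta),
\]
with absolute constants. The lemma follows from Markov's inequality.
\end{proof}

Fix $\theta\in(0,1/100]$ with $C_0\theta\le\min\{1,\delta2^{-b-1}\}$, and fix the marks as in the lemma.

\medskip
\noindent\textbf{Directions.}
We process the patches in a fixed order, in which each comes after those above it. In a patch, we first choose the directions of the walk edges, from the root down, and then the offset.

Let $e$ be a walk edge with block $I$. If $e$ has rank $1$, we first sample a number $R$. It is the size of a uniformly random subset of $I$, among those whose size is odd and lies between $(\frac12-\gamma)B$ and $L$. The edges of the same phase below $e$ inherit $R$.

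Let $F(e)$ be the set of directions used an odd number of times by the edges of the same phase above $e$. If the rank of $e$ is at most $(L+R)/2$, we call $e$ an \emph{up edge} and choose its direction uniformly from $I\setminus F(e)$. Otherwise $e$ is a \emph{down edge}, and we choose its direction uniformly from $F(e)$. In both cases we exclude the directions already given to edges of the same phase in the same patch.

At least $A$ choices are always available. Along a complete phase, exactly $R$ directions are used an odd number of times. The choices made in different phases are mutually independent, and they ignore the offsets.

Now let $P$ be a patch other than the top one. For $u\in P$, let $\varphi'(u)$ be the sum of the directions on the path from the root to $u$, omitting the entry edge of $P$. A direction $i$ in the block of the offset of $P$ is \emph{admissible} if none of the points $\varphi'(u)+e_i$, for $u\in P$, is the image of a vertex of an earlier patch. If at least a fraction $1/(1+\theta)$ of the block is admissible, we choose the offset uniformly among the admissible directions. Otherwise we say that $P$ \emph{fails}, and we choose the offset uniformly in the block. This completes the definition of $\varphi$.

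\begin{lemma}\label{lem:inj}
If no patch fails, then $\varphi$ is injective.
\end{lemma}

\begin{proof}
Different patches have disjoint images, by admissibility. Consider a path with at least one edge inside a patch. If it has a walk edge, then the direction of that edge occurs only once on the path, by the exclusion rule and~\eqref{eq:star}. Otherwise the path is a single cancelling edge. In both cases its ends have different images.
\end{proof}

\subsection{How the walk spreads}

In the \emph{reference process}, the walk edges are chosen as above, but the offsets are uniform in their blocks and independent of everything else. For a vertex $v$, let $\Prob_{v,k}$ and $\E_{v,k}$ denote probability and expectation in the reference process, conditionally on the choices made in $P_k(v),P_{k+1}(v),\dots$. If $P_k(v)$ does not exist, there is no conditioning.

\begin{lemma}\label{lem:phase}
Suppose that $P_{k-1}(v)$ exists, and that some phase has exactly $s$ edges on the path from the root of $P_{k-1}(v)$ to $v$. Under $\Prob_{v,k}$, their directions sum to any given vector with probability $O(3.8^{-s})$.
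\end{lemma}

\begin{proof}
Condition on the value of $R$ for these edges. They consist of $s_1$ up edges followed by $s_2\le\gamma B$ down edges. The up edges have distinct directions, forming a set $U$. The down edges have distinct directions, forming a set $V$.

Given the directions of the up edges, the sum determines $V$. So the probability is at most $s_2!/A^{s_2}\le(3\gamma)^{s_2}$. If $s_2\ge s/200$, this is at most $4^{-s}$.

Now suppose that $s_2<s/200$. Let $F$ be the set $F(e)$ of the first of the $s$ edges, which is fixed by the conditioning. The sum determines $U\mathbin{\triangle}V$. We have $U\cap F=\emptyset$ and $V\setminus U\subseteq F$, so the sum determines both $U\setminus V$ and $V\setminus U$, and hence also $|U\cap V|\le s_2$. Thus at most $\binom{B+1}{s_2}s_1!\,s_2!$ sequences of directions have the given sum. The $j$-th last up edge has at least $A+j$ choices, and each down edge has at least $A$. So the probability is at most
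\[
\binom{B+1}{s_2}\frac{s_2!}{A^{s_2}}\prod_{j=1}^{s_1}\frac{j}{A+j}\le3^{s_2}\binom{A+s_1}{s_1}^{-1}.
\]
Let $m=\min\{s_1,A\}$. Since $s_1\le L$, we have $m\ge(1-7\gamma)s_1$. The last binomial coefficient is therefore at least $\binom{2m}{m}=\Omega(3.9^{s_1})$. Finally, $3^{1/200}\cdot3.9^{-199/200}<1/3.8$.
\end{proof}

\begin{lemma}\label{lem:spread}
Let $2\le k\le h$, and suppose that $P_{k-1}(v)$ exists. For all $x\in Q_d$,
\begin{equation}\label{eq:near}
\Prob_{v,k}(\varphi(v)=x)=O(d^{-40}\cdot3.1^{-kr}).
\end{equation}
If $k=h$, then for all $x\in Q_d$ and every direction $i$,
\begin{align}
\Prob_{v,h}(\varphi(v)=x)&\le(1+o(1))2^{b-d},\label{eq:far}\\
\Prob_{v,h}(\varphi(v)=x,\ \dir(v)=i)&=O(2^{-d}/d).\label{eq:fardir}
\end{align}
All bounds are uniform in $k$, $v$, $x$, $i$ and the conditioning.
\end{lemma}

\begin{proof}
Condition also on all the offsets. The path from the root of $P_{k-1}(v)$ to the parent of $v$ has at least $(k-1)(r-7)$ walk edges.

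Take the first $b$ phases that occur on the path from the root of $P_{k-1}(v)$ to $v$, or all of them if there are fewer. Together they have at least
\[
\min\{(k-1)(r-7),(b-1)L\}\ge0.98(k-1)r
\]
edges on this path. These phases are independent and use different blocks. Condition on all other phases. Then Lemma~\ref{lem:phase} bounds the probability in~\eqref{eq:near} by $O(3.8^{-0.98kr})=O(3.6^{-kr})$. Lemma~\ref{lem:sum}, applied instead to the last $800$ walk edges above $v$, bounds it by $O(d^{-400})$. The geometric mean of these two bounds, with weights $0.9$ and $0.1$, gives~\eqref{eq:near}, since $3.6^{0.9}>3.1$.

If $k=h$, the path to the parent of $v$ has at least $(b+1)L$ walk edges, so it contains $b$ consecutive complete phases. Consider one of them, with block $I$. It begins at or below the root of $P_{h-1}(v)$, so the rule for its choices is invariant under permutations of $I$. Given $R$, the sum of its directions along the path is therefore a uniformly random $R$-subset of $I$. Hence this sum is uniform among the subsets from which $R$ was sampled. By the law of large numbers, there are $(1-o(1))2^{|I|-1}$ of these. Multiplying over the $b$ phases gives~\eqref{eq:far}, both for $v$ and for its parent.

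It remains to prove~\eqref{eq:fardir}. If the edge from $v$ to its parent is a walk edge, apply the bound for the parent. The edge then has direction $i$ with conditional probability at most $1/A$. Otherwise, $\dir(v)$ is the offset of some $P_j(v)$ with $j\le d/(20r)+1<h$. Under $\Prob_{v,h}$ this offset equals $i$ with probability at most $1/B$, and~\eqref{eq:far} holds conditionally on all offsets.
\end{proof}

\subsection{Concentration}

A \emph{test with bound $g^*$} is a family of functions $g_v\colon Q_d\times\{1,\dots,d\}\to[0,g^*]$ such that $\sum_x\max_ig_v(x,i)\le M$ for all $v$. For $0\le k\le h$, put
\[
y_k(v)=(1+\theta)^{\lambda_k(v)}\,\E_{v,k}\big[g_v(\varphi(v),\dir(v))\big],\qquad Y_k=\sum_vy_k(v).
\]
We evaluate these conditional expectations at the choices made by the \emph{actual} process. In particular, $Y_0=\sum_vg_v(\varphi(v),\dir(v))$ is the quantity that we wish to bound.

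Call $v$ \emph{deep} if $P_{h-1}(v)$ exists. Let $C_1=2\cdot9^r$, and put $m_0=m_1=C_1g^*$ and $m_k=d^{-20}$ for $k\ge2$.

\begin{lemma}\label{lem:conc}
For every test, every $0\le k<h$ and every $a>0$, with probability at least $1-e^{-10d}$ we have
\[
Y_k\le e^aY_{k+1}+10d\,m_k/a.
\]
Moreover, the vertices that are not deep contribute at most $C_1g^*+d^{-19}$ to $Y_h$.
\end{lemma}

\begin{proof}
For a patch $P$, let $Z_P$ be the sum of $y_k(v)$ over the vertices $v$ with $P_k(v)=P$. It is determined once $P$ has been processed. There are fewer than $3^{(k+1)r}$ such vertices, so $Z_P\le m_k$ when $k\le1$. When $k\ge2$, the bound~\eqref{eq:near} gives
\[
Z_P\le3^{(k+1)r}(1+\theta)^kM\cdot O(d^{-40}\cdot3.1^{-kr})\le d^{-20}=m_k.
\]

Let $P_k(v)=P$. We claim that, in the actual process,
\[
\E[\,y_k(v)\mid\text{all choices made before $P$}\,]\le y_{k+1}(v).
\]
The walk edges of $P$ have the same conditional law in both processes. If $P$ has no offset, or if its offset is not live at $v$, then $y_k(v)$ does not depend on that offset, and equality holds. If the offset is live, then each of its values is at most $1+\theta$ times as likely as in the reference process. This factor is accounted for, because $\lambda_{k+1}(v)=\lambda_k(v)+1$. The claim follows.

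If $P_k(v)$ does not exist, then $y_k(v)=y_{k+1}(v)$. So the first assertion follows from Lemma~\ref{lem:mart}, applied to the variables $Z_P$ with $u=10d$.

If $v$ is not deep, then $P_{k-1}(v)$ is the top patch for some $1\le k<h$, and $y_h(v)=y_k(v)$. For each $k$ there are fewer than $3^{kr}$ such vertices. They contribute at most $C_1g^*$ if $k=1$, and at most $d^{-20}$ if $k\ge2$, again by~\eqref{eq:near}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:tech}}

We start with conclusion~(2). Consider a test with bound $d^{-10}$. Apply Lemma~\ref{lem:conc} with $a=d^{-2}$ for every $k$. With probability at least $1-de^{-10d}$, we obtain
\begin{equation}\label{eq:chain}
Y_0\le e^{1/d}\sum_{v\text{ deep}}y_h(v)+O(d^{-6}).
\end{equation}

Let $(g_v)$ be a family as in conclusion~(2), and first take the test $g_v(x,i)=g_v(x)$. Let $G_v\le w(v)$ be the sum of $g_v(x)$ over the points $x$ with signature $\pi(v)$. By~\eqref{eq:far} and Lemma~\ref{lem:marks},
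\[
\sum_{v\text{ deep}}y_h(v)\le(1+o(1))2^{b-d}\sum_v\omega(v)G_v\le(1+o(1))\Big(2^{b-d}\sum_vG_v+\frac\delta2\Big).
\]
Since $2^{b-d}\sum_vG_v\le2^b$, this and~\eqref{eq:chain} give~\eqref{eq:load}.

Next fix a direction $i$, and take the test that equals $g_v(x)$ in direction $i$ and is zero in all other directions. By~\eqref{eq:fardir} and Lemma~\ref{lem:marks},
\[
\sum_{v\text{ deep}}y_h(v)=O(2^{-d}/d)\sum_v\omega(v)w(v)=O(1/d),
\]
which gives~\eqref{eq:dir}. We have used $d+1$ tests, so the total failure probability is less than $e^{-5d}$.

We turn to conclusion~(1). Define
\[
\delta'=\min\Big\{\delta,\frac{\theta}{4b\cdot3^r}\Big\},\qquad
\alpha_0=\frac{30C_1}{\delta'},\qquad
\alpha_1=e^{\alpha_0}\alpha_0,\qquad
\rho=\frac{\delta'}{2^{b+5}e^{\alpha_0+\alpha_1}}.
\]
These constants depend only on $b$ and $\delta$. Fix $z\in Q_d$. Take the test $g_v(x,i)$ that equals $1/d$ if $x$ is adjacent to $z$, and is zero otherwise. Then $dY_0$ is the number of vertices of $S$ that are mapped to neighbours of $z$.

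By~\eqref{eq:far}, Lemma~\ref{lem:marks} and the last part of Lemma~\ref{lem:conc},
\[
Y_h\le2\cdot2^{b-d}\sum_v\omega(v)+o(1)\le2^{b+2}\rho+o(1).
\]
Apply Lemma~\ref{lem:conc} with $a=d^{-2}$ for $k\ge2$, with $a=\alpha_1$ for $k=1$, and with $a=\alpha_0$ for $k=0$. With probability at least $1-de^{-10d}$, we get $Y_2\le2^{b+3}\rho+o(1)$ and
\[
Y_0\le e^{\alpha_0+\alpha_1}Y_2+\frac{10C_1e^{\alpha_0}}{\alpha_1}+\frac{10C_1}{\alpha_0}\le\frac{\delta'}4+\frac{\delta'}3+\frac{\delta'}3+o(1)\le\delta'.
\]
By a union bound, with probability $1-o(1)$ this holds for all $z$ at once.

Suppose that it does. When a patch $P$ is processed, each of the fewer than $3^r$ points $\varphi'(u)$ has at most $\delta'd$ neighbours that are already used. So at most $3^r\delta'd\le\theta B/2$ directions are inadmissible. As $1-\theta/2\ge1/(1+\theta)$, the patch does not fail. By Lemma~\ref{lem:inj}, the map $\varphi$ is injective. This completes the proof of Theorem~\ref{thm:tech}, and hence of Theorems~\ref{thm:BI} and~\ref{thm:main}.\qed

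\section{Conclusion}

Our proof needs $d$ to be very large, so the conjecture of Bhatt and Ipsen remains open in small dimensions. The exact form of Havel's conjecture also remains open. A proof of it would have to distinguish degree $3$ from degree $4$, which our argument does not: a spanning tree of $Q_d$ has radius at least $d$, whereas a tree of maximum degree $4$ with $2^{d-1}$ vertices in each colour class can have radius about $d/\log_23$. A natural next case is that of binary trees with radius much larger than $d$ and with linearly many leaves in each colour class, where the leaves might be used to absorb the uncovered vertices.

\begin{thebibliography}{99}

\bibitem{APP} F.~Afrati, C.~H. Papadimitriou and G.~Papageorgiou. The complexity of cubical graphs. \emph{Information and Control} 66:53--60, 1985.

\bibitem{AKS} N.~Alon, M.~Krivelevich and B.~Sudakov. Embedding nearly-spanning bounded degree trees. \emph{Combinatorica} 27:629--644, 2007.

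\bibitem{BMUW} S.~Bezrukov, B.~Monien, W.~Unger and G.~Wechsung. Embedding ladders and caterpillars into the hypercube. \emph{Discrete Applied Mathematics} 83:21--29, 1998.

\bibitem{BC} S.~N. Bhatt and J.-Y. Cai. Taking random walks to grow trees in hypercubes. \emph{Journal of the ACM} 40:741--764, 1993.

\bibitem{BCLR89} S.~N. Bhatt, F.~R.~K. Chung, F.~T. Leighton and A.~L. Rosenberg. Universal graphs for bounded-degree trees and planar graphs. \emph{SIAM Journal on Discrete Mathematics} 2:145--155, 1989.

\bibitem{BCLR92} S.~N. Bhatt, F.~R.~K. Chung, F.~T. Leighton and A.~L. Rosenberg. Efficient embeddings of trees in hypercubes. \emph{SIAM Journal on Computing} 21:151--162, 1992.

\bibitem{BI} S.~N. Bhatt and I.~C.~F. Ipsen. How to embed trees in hypercubes. Research Report YALEU/DCS/RR-443, Yale University, 1985.

\bibitem{CG} F.~R.~K. Chung and R.~L. Graham. On universal graphs for spanning trees. \emph{Journal of the London Mathematical Society} (2) 27:203--211, 1983.

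\bibitem{CEGKO} P.~Condon, A.~Espuny D\'iaz, A.~Gir\~ao, D.~K\"uhn and D.~Osthus. Hamiltonicity of random subgraphs of the hypercube. arXiv:2007.02891.

\bibitem{DP} M.~Delcourt and L.~Postle. Finding an almost perfect matching in a hypergraph avoiding forbidden submatchings. arXiv:2204.08981.

\bibitem{DGJMMW} V.~Dujmovi\'c, C.~Gavoille, G.~Joret, P.~Micek, P.~Morin and D.~R. Wood. You can have it all: small sparse induced-universal graphs for minor-closed classes. arXiv:2611.14194.

\bibitem{EJM} L.~Esperet, G.~Joret and P.~Morin. Sparse universal graphs for planarity. \emph{Journal of the London Mathematical Society}, 2023. arXiv:2010.05779.

\bibitem{FP} J.~Friedman and N.~Pippenger. Expanding graphs contain all small trees. \emph{Combinatorica} 7:71--76, 1987.

\bibitem{Havel} I.~Havel. On Hamiltonian circuits and spanning trees of hypercubes. \emph{\v{C}asopis pro p\v{e}stov\'an\'i matematiky} 109:135--152, 1984.

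\bibitem{Kahn} J.~Kahn. Asymptotically good list-colorings. \emph{Journal of Combinatorial Theory, Series A} 73:1--59, 1996.

\bibitem{LNRS} F.~T. Leighton, M.~J. Newman, A.~G. Ranade and E.~J. Schwabe. Dynamic tree embeddings in butterflies and hypercubes. \emph{SIAM Journal on Computing} 21:639--654, 1992.

\bibitem{MS} B.~Monien and I.~H. Sudborough. Simulating binary trees on hypercubes. In \emph{VLSI Algorithms and Architectures}, Lecture Notes in Computer Science 319, pages 170--180. Springer, 1988.

\bibitem{Montgomery} R.~Montgomery. Spanning trees in random graphs. \emph{Advances in Mathematics} 356:106793, 2019.

\bibitem{PS} N.~Pippenger and J.~Spencer. Asymptotic behavior of the chromatic index for hypergraphs. \emph{Journal of Combinatorial Theory, Series A} 51:24--42, 1989.

\bibitem{Wagner} A.~S. Wagner. Embedding arbitrary binary trees in a hypercube. \emph{Journal of Parallel and Distributed Computing} 7:503--520, 1989.

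\end{thebibliography}

\end{document}
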